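\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\sE}{\mathscr E}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\tV}{\tilde V}
\newcommand{\tG}{\tilde G}
\newcommand{\tf}{\tilde f}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ddt}{\frac{d}{dt}}

\begin{document}
\title[Stability of shock waves for long-range collisions]{Asymptotic stability of Riemann solutions with shock waves to the Landau and non-cutoff Boltzmann equations}
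\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper proves the nonlinear time-asymptotic stability, up to a shift, of weak shock profiles for the Landau equation with Coulomb interaction and for the Boltzmann equation without angular cutoff, for every inverse power law. The same conclusion holds for every weak Riemann pattern without vortex sheet, that is, for any combination of shocks, rarefaction waves and a contact wave. The perturbation is only required to be small in $H^1_xL^2_\xi$, with no zero mass condition and no additional velocity weight. We first construct the shock profiles. We then apply the method of $a$-contraction with shifts to the fluid part of the solution alone, inserting by hand a fraction of the Navier-Stokes dissipation. The inserted term is recovered from the microscopic equation. Finally, we deduce convergence to the Riemann solution of the Euler equations as the Knudsen number $\tau$ tends to zero, at the rate $\tau^{1/4}$ in $L^2$.
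\end{abstract}
\maketitle

\section{Introduction}
A collisional plasma or a dilute gas with slab symmetry is described by the kinetic equation
\begin{equation}\label{kin}
\partial_tF+\xi_1\partial_xF=Q(F,F),\qquad (t,x,\xi)\in(0,\infty)\times\R\times\R^3,
\end{equation}
where $F\ge0$ is the density of particles with position $x$ and velocity $\xi$. We consider the two standard models of long-range interaction. The first is the Landau operator with Coulomb potential,
\begin{equation}\label{landau}
Q(F,G)=\mathrm{div}_\xi\int_{\R^3}\frac{|z|^2\mathrm I_3-z\otimes z}{|z|^3}\big(F(\xi_*)\nabla G(\xi)-G(\xi)\nabla F(\xi_*)\big)d\xi_*,\qquad z=\xi-\xi_*.
\end{equation}
The second is the Boltzmann operator of an inverse power law,
\begin{equation}\label{boltz}
Q(F,G)=\int_{\R^3}\int_{\mathbb S^2}|\xi-\xi_*|^{1-4\alpha}\,\mathsf b(\cos\vartheta)\,(F'_*G'-F_*G)\,d\sigma\,d\xi_*,\qquad 0<\alpha<1.
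\end{equation}
Here primes refer to post-collisional velocities, the deviation angle $\vartheta$ lies in $(0,\pi/2]$, and $\mathsf b(\cos\vartheta)\sin\vartheta$ is comparable to $\vartheta^{-1-2\alpha}$.

The equilibria are the Maxwellians
\[
M_V=\frac{1}{v(2\pi\theta)^{3/2}}\exp\Big(-\frac{|\xi-u|^2}{2\theta}\Big),\qquad V=(v,u,E),\qquad E=\frac32\theta+\frac{|u|^2}2,
\]
where $v$, $u\in\R^3$, $\theta$ and $p=\theta/v$ are the specific volume, velocity, temperature and pressure. To any $F$ we associate the vector $V$ for which $M_V$ has the same mass, momentum and energy. We prescribe
\begin{equation}\label{data}
F(0,x,\xi)=F_0(x,\xi)\to M_{V_\pm}(\xi)\quad(x\to\pm\infty),\qquad u_\pm=(u_{1\pm},0,0).
\end{equation}
By Galilean invariance and scaling we take $V_-=(1,0,\frac32)$, and we write
\[
\mu=M_{V_-},\qquad F=\mu+\sqrt\mu f,\qquad m(V)=\frac{M_V-\mu}{\sqrt\mu},\qquad \delta=|V_+-V_-|.
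\]

Let $y$ be the mass coordinate, defined by $dy=v^{-1}(dx-u_1dt)$ and $y(0,0)=0$. The large-time behavior of \eqref{kin}, \eqref{data} is expected to be governed by the Riemann problem
\begin{equation}\label{euler}
V_t+\Phi(V)_y=0,\qquad \Phi(V)=(-u_1,p,0,0,pu_1),\qquad V(0,y)=V_\pm\quad(\pm y>0).
\end{equation}
The matrix $A=\Phi'$ has the genuinely nonlinear eigenvalues $\lambda_3=-\lambda_1=\sqrt{5p/3v}$ and the triple eigenvalue $0$. For small $\delta$ the solution of \eqref{euler} has four constant states $U_0=V_-$, $U_1$, $U_2$, $U_3=V_+$. The $i$-th wave joins $U_{i-1}$ to $U_i$. It is a Lax shock or a rarefaction wave for $i=1,3$, and a contact discontinuity for $i=2$.

For the Boltzmann equation with angular cutoff, weak shock profiles were constructed by Caflisch and Nicolaenko \cite{CN}. For hard spheres, Liu and Yu \cite{LY} proved their positivity and their stability under a zero mass condition, which Yu \cite{Yu2} removed. Rarefaction and contact waves were treated in \cite{LYYZ,HXY}, and the Euler limit in the presence of shocks in \cite{Yu1,HWWY}. Patterns which contain both a shock and a rarefaction wave became accessible through the method of $a$-contraction with shifts of Kang and Vasseur \cite{KV}. Kang, Vasseur and Wang \cite{KVW1,KVW2} settled that problem for the Navier-Stokes equations, Han, Kang and Kim \cite{HKK} treated two shocks, and Wang and Yu \cite{WY} obtained the stability of generic Riemann solutions for hard spheres. Recent extensions of the method include \cite{CE,GLWX,HK,KMV}.

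Much less is known for long-range interactions. For the Landau equation, rarefaction waves and contact waves were studied by Duan, Yang and Yu \cite{DYY1,DYY2}. Weak shock profiles were constructed by Albritton, Bedrossian and Novack \cite{ABN} for the Landau equation and by Wynter \cite{Wy} for a class of non-cutoff Boltzmann kernels. To our knowledge, the stability of even a single shock has remained open for \eqref{landau} and \eqref{boltz}. There are two obstacles. First, energy estimates for a shock use an $x$-dependent weight $a$, and the transport operator then produces the term $a_x\xi_1f^2$. The hard sphere dissipation absorbs the factor $\xi_1$, whereas the Coulomb dissipation controls only $(1+|\xi|)^{-1}f^2$. Second, the linearized operator may have no spectral gap, and the tails of the profile need not be comparable to those of a Navier-Stokes profile.

Our starting point is an idea which Guan and Hu \cite{GH} used for the Navier-Stokes equations with a relaxed stress tensor. The entropy balance of that system contains no gradient term. They add and subtract a fraction of the missing viscous dissipation, spend it in the Poincar\'e inequality of the $a$-contraction method, and recover it afterwards from the stress equation and the first-order energy estimate. We do the same, with the whole non-Maxwellian part of $F$ in the role of the stress.

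This also removes the first obstacle. Since the gradient is eventually controlled, we can put the weight on the five fluid variables only. The fluid and microscopic fluxes then no longer cancel exactly, but the defect is a small multiple of the recovered dissipation. The microscopic part is estimated in an unweighted norm, for which transport is skew-symmetric. For the second obstacle, we build the weight and the shift from an explicit Burgers profile, and we handle the tails of the true profile by a Hardy-type inequality.

To state the results, let $\tf$ be the superposition \eqref{ansatz} of the shifted shock profiles, the smooth rarefaction waves and the viscous contact wave associated with \eqref{euler}. The strength of the $i$-th wave is $\delta_i$, and $\|\cdot\|_\sigma$ is the dissipation norm of Section 2.1.

\begin{theorem}\label{th1}
Let $Q$ be given by \eqref{landau} or \eqref{boltz}. There are constants $\delta_0,\ve_0,C_0>0$, depending only on $Q$, with the following property. Suppose that $\delta\le\delta_0$ and that $F_0=\mu+\sqrt\mu f_0\ge0$ satisfies
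\begin{equation}\label{small}
\sum_\pm\|f_0-m(V_\pm)\|_{L^2(\R_\pm\times\R^3)}+\|\partial_xf_0\|_{L^2(\R\times\R^3)}\le\ve_0 .
\end{equation}
Then \eqref{kin}, \eqref{data} has a global solution $F\ge0$, unique in the class of Theorem \ref{local}. Moreover, there is a $C^1$ shift $X_i(t)$ for each shock such that
\begin{equation}\label{main}
\begin{aligned}
\sup_{t\ge0}\|f-\tf\|^2_{H^1_yL^2_\xi}+\int_0^\infty\Big(\|\partial_y(f-\tf)\|_\sigma^2+\sum_i\delta_i|\dot X_i|^2\Big)dt\qquad\\
\le C_0\Big(\|(f-\tf)(0)\|^2_{H^1_yL^2_\xi}+\delta^{1/3}\Big)
\end{aligned}
\end{equation}
and
\begin{equation}\label{limit}
\lim_{t\to\infty}\sup_{y\in\R}\|(f-\tf)(t,y,\cdot)\|_{L^2(\R^3)}=0,\qquad \lim_{t\to\infty}\dot X_i(t)=0 .
\end{equation}
If the Riemann solution is a single shock, then $\mu+\sqrt\mu\tf$ is a shifted nonnegative traveling wave, and \eqref{main} holds without the term $\delta^{1/3}$.
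\end{theorem}

No relation between the wave strengths is assumed, and any of the waves may be absent. Since \eqref{main} is uniform in time, it also yields a fluid limit.

\begin{theorem}\label{th2}
Let $\delta\le\delta_0$ and $\tau>0$. Let $F_0^\tau=\mu+\sqrt\mu f^\tau_0\ge0$ be such that $f_0^\tau(\tau x,\xi)$ satisfies \eqref{small}. Then the equation $\partial_tF+\xi_1\partial_xF=\tau^{-1}Q(F,F)$ has a global solution $\mu+\sqrt\mu f^\tau$ with this initial value, and
\[
\|f^\tau(t)-m(V^E(t))\|_{L^2(\R\times\R^3)}\le C(\tau^2+\tau t)^{1/4}\qquad\text{for all }t\ge0 .
\]
Here $V^E(t,x)$ is the solution of \eqref{euler} in Eulerian coordinates, and $C$ depends only on $Q$.
\end{theorem}

In Section 2 we construct the waves, the shifts and the weight. Section 3 states the a priori estimates (Proposition \ref{p1}) and derives Theorem \ref{th1} from them. These estimates are proved in Section 4, and Theorem \ref{th2} is proved in Section 5.

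\textbf{Notations:} $|\cdot|$ and $\la\cdot,\cdot\ra$ are the norm and the scalar product of $L^2(\R^3_\xi)$; $|\cdot|$ also denotes the Euclidean norm. Double bars and $(\cdot,\cdot)$ indicate a further $L^2$ integration in the space variable. We put $w=(1+|\xi|^2)^{1/2}$. A subscript $-$ on a function of $V$ denotes its value at $V_-$. For a smooth function $\Upsilon$ we write $\Upsilon(V|\tV)=\Upsilon(V)-\Upsilon(\tV)-\Upsilon'(\tV)(V-\tV)$. Constants $c,C>0$ depend only on $Q$.

\section{Preliminaries}

\subsection{Collision operator and macro-micro decomposition}
Define
\[
\Gamma(f,g)=\mu^{-1/2}Q(\sqrt\mu f,\sqrt\mu g),\qquad Lg=-\Gamma(\sqrt\mu,g)-\Gamma(g,\sqrt\mu),\qquad \cQ(f)=-Lf+\Gamma(f,f).
\]
The operator $L$ is symmetric and nonnegative, with kernel $\cN=\sqrt\mu\,\mathrm{span}\{1,\xi,|\xi|^2\}$, and $\Gamma(f,f)\perp\cN$. Let $P$ be the orthogonal projection onto $\cN$. Put $|g|_\sigma^2=\la Lg,g\ra+|Pg|^2$ and let $|\cdot|_*$ be the dual norm. The spaces $\cH_k$ and $\cH_k^*$ are the completions of the Schwartz class for the norms $|g|_{\sigma,k}=|w^kg|_\sigma$ and $|g|_{*,k}=|w^kg|_*$.

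The norm $|\cdot|_\sigma$ is equivalent to the usual anisotropic norms. We use the following known estimates; see \cite{Guo,SG,SZ} for \eqref{landau}, \cite{GS,AMUXY} for \eqref{boltz}, and \cite{DLSS} for both.

\begin{lemma}\label{coll}
For each integer $k\ge0$ there are constants such that
\begin{gather}
|w^{-1/2}g|\le C|g|_\sigma,\qquad |g|_{\sigma,k}\le C|g|_{\sigma,k+1},\qquad \la Lg,w^{2k}g\ra\ge c|g|_{\sigma,k}^2-C|g|_\sigma^2,\label{c1}\\
|\Gamma(f,g)|_*\le C\min\{|f|\,|g|_\sigma,\ |f|_\sigma|g|_{\sigma,1}\},\label{c2}\\
|\Gamma(f,g)|_{*,k}\le C|f|_{\sigma,k}|g|_{\sigma,k}\qquad(k\ge1).\label{c3}
\end{gather}
\end{lemma}

In particular, $|g|\le C|g|_{\sigma,1}$ and $|g|_{*,k}+|\xi_1g|_{*,k}\le C|g|_{\sigma,k+2}$. Suppose that $\cL$ is the sum of $L$ and finitely many operators $\la a_j,\cdot\ra b_j$, where $w^ka_j,w^kb_j\in L^2$ for all $k$, and that $\la\cL g,g\ra\ge c|g|^2_\sigma$. Then \eqref{c1} gives
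\begin{equation}\label{coer}
\la\cL g,(C_k+w^{2k})g\ra\ge c|g|^2_{\sigma,k}
\end{equation}
for large $C_k$. By the Lax-Milgram theorem, $\cL:\cH_k\to\cH_k^*$ is an isomorphism. This applies to $L+P$, so that $L^{-1}:\cH_k^*\cap\cN^\perp\to\cH_k\cap\cN^\perp$ is bounded.

Near $V_-$, the map $m$ is smooth with values in the Schwartz class. We have $m(V_-)=0$, and $m'_-$ is an isomorphism of $\R^5$ onto $\cN$. Following \cite{LY,LYY}, we write $f=m(V)+G$ with $G\perp\cN$. Then
\[
\cQ(f)=-L_VG+\Gamma(G,G),\qquad L_V=L-\Gamma(m(V),\cdot)-\Gamma(\cdot,m(V)).
\]
For $V$ near $V_-$, the inverse $L_V^{-1}:\cH_2^*\cap\cN^\perp\to\cH_2\cap\cN^\perp$ exists and is smooth in $V$. Define
\[
T(V)=\frac{\xi_1-u_1}v,\qquad K(V)=T(V)m'(V)-m'(V)A(V),\qquad BG=\int\xi_1\Big(0,\xi,\frac{|\xi|^2}2\Big)\sqrt\mu\,G\,d\xi .
\]
The range of $K(V)$ lies in $\cN^\perp$, because \eqref{euler} is the moment system of local Maxwellians. Put
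\begin{equation}\label{R}
\begin{aligned}
\cR_0(V,G)&=V_t+\Phi(V)_y+BG_y,\\
\cR_1(V,G)&=G_t+T(V)G_y-m'(V)BG_y+K(V)V_y+L_VG-\Gamma(G,G).
\end{aligned}
\end{equation}
For any pair $(V,G)$ and $f=m(V)+G$ we have the identity
\begin{equation}\label{ident}
f_t+T(V)f_y-\cQ(f)=m'(V)\cR_0(V,G)+\cR_1(V,G).
\end{equation}
In the variables $(t,y)$, equation \eqref{kin} says that the left side vanishes, and its five conservation laws say that $\cR_0=0$. Thus \eqref{kin} is equivalent to $\cR_0=\cR_1=0$.

The entropy $\eta(V)=-\log v-\frac32\log\theta$ is strictly convex and satisfies
\begin{equation}\label{eta}
\eta'=\theta^{-1}(-p,u,-1),\qquad \eta'A=0,\qquad \eta''A\ \text{ is symmetric}.
\end{equation}
The last four components of $\eta'$ are the coefficients of $\xi$ and $|\xi|^2/2$ in $\log M_V$. Hence
\begin{equation}\label{dual}
\la K_-z,G\ra=\eta''_-z\cdot BG\qquad\text{for }z=(z_v,z_u,z_E)\in\R^5,\ G\perp\cN .
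\end{equation}
Since $K_-z=(I-P)\big[\xi_1(z_u\cdot\xi+z_E|\xi|^2/3)\sqrt\mu\big]$ vanishes only if $z_u=0$ and $z_E=0$, we have
\begin{equation}\label{dform}
d(z):=\la Jz,K_-z\ra=|Jz|_\sigma^2\ge c(|z_u|^2+z_E^2),\qquad J:=L^{-1}K_- .
\end{equation}
The form $d$ is the Navier-Stokes-Fourier dissipation at $V_-$. For $i=1,3$, let $r_i$ be the eigenvector of $A_-$ for $\lambda_i(V_-)$, normalized by
\[
l_i\cdot r_i=1,\quad l_i:=\eta''_-r_i,\qquad \kappa_i:=\nabla\lambda_i(V_-)\cdot r_i=l_i\cdot\Phi''_-(r_i,r_i)>0 .
\]
Its $u_1$ component is not zero, so $d_i:=d(r_i)>0$.

\subsection{Kinetic shock wave}
We need the profile in the spaces $\cH_k$ attached to the fixed Maxwellian $\mu$, with bounds that remain valid when $\delta_i\ll\delta$. We therefore give a construction. The reduction to a scalar equation, with a finite-rank modification of $L$, follows the idea of \cite{CN}.

\begin{lemma}\label{shock}
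Let the $i$-th wave be a shock of speed $c_i$, and let $\delta$ be small. Let $Y$ solve
\begin{equation}\label{logistic}
Y'=\nu_0Y(1-Y),\qquad Y(0)=\tfrac12,\qquad \nu_0=\frac{\kappa_i}{2d_i}.
\end{equation}
There are a number $\delta_i$ comparable to $|U_i-U_{i-1}|$ and a solution $(V^i,G^i)(y-c_it)$ of $\cR_0=\cR_1=0$, joining $(U_{i-1},0)$ to $(U_i,0)$, such that
\begin{equation}\label{sh}
\begin{gathered}
|V^i_y(y)+\delta_i^2Y'(\delta_iy)r_i|\le C\delta\varpi_i,\qquad |G^i|_{\sigma,2}\le C\varpi_i,\\
|V^i_{yy}|+|G^i_y|_{\sigma,2}+|G^i_{yy}|_{\sigma,2}\le C\delta_i\varpi_i,\qquad\text{where }\ \varpi_i=\delta_i^2(1+\delta_i|y|)^{-3}.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Let $s$ be the Eulerian speed of the shock. Put $\cA=\xi_1-s$, $f_l=m(U_{i-1})$ and $f_r=m(U_i)$. The Rankine-Hugoniot condition reads $P\cA(f_r-f_l)=0$, and we must solve $\cA f_x=\cQ(f)$. We regard $(U_{i-1},s)$ as a parameter. It lies within $C\delta$ of the \emph{base value} $(V_-,\lambda_i(V_-))$, at which we write $\cA_0$ for $\cA$.

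\emph{Step 1: an equivalent system.} Put $\hat r=m'_-r_i$ and $\psi=Jr_i$. Then $\cA_0\hat r=K_-r_i=L\psi$ and $\la L\psi,\psi\ra=d_i$. Let $e_1,\dots,e_5$ be a basis of $\cN$, and let $e_6=\psi/d_i$.

The symmetric matrix $\mathbb A=(\la\cA e_j,e_k\ra)_{j,k\le6}$ is invertible. It suffices to check this at the base value. Suppose that $\cA_0(n+a\psi)$ is orthogonal to all $e_j$, where $n\in\cN$ and $a\in\R$. Pairing with $\hat r$ gives $a=0$. Then $P\cA_0n=0$, so $n$ is a multiple of $\hat r$, since $\lambda_i$ is simple. Pairing with $\psi$ gives $n=0$.

Let $\chi\in\mathrm{span}\{e_j\}$ be defined by $P\cA\chi=0$ and $\la\cA\chi,e_6\ra=1$. At the base value, $\chi=\hat r$. For $f=f_l+b\chi+h$ with $b\in\R$, set
\begin{align*}
N(b,h)&=\la e_6,\cQ(f)\ra+d_i^{-1}\la\cA\hat r,h\ra,\\
\Xi(b,h)&=-\cQ(f)+\la e_6,\cQ(f)\ra\cA\chi+\sum_{j\le6}\la\cA e_j,h\ra\cA e_j,
\end{align*}
and consider the system
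\begin{equation}\label{bh}
b_x=N(b,h),\qquad \cA h_x+\Xi(b,h)=0 .
\end{equation}
The sum of the first two terms of $\Xi$ is orthogonal to every $e_j$. Hence the vector $\mathsf y=(\la\cA e_j,h\ra)_j$ solves $\mathsf y_x+\mathbb A\mathsf y=0$. As $\mathbb A$ is symmetric and invertible, $\mathsf y$ vanishes if it is bounded. Therefore every bounded solution of \eqref{bh} gives a solution of $\cA f_x=\cQ(f)$.

By \eqref{c3}, $(N,\Xi)$ is a quadratic map from $\R\times\cH_k$ to $\R\times\cH_k^*$ for $k\ge1$. At the base value and at $(b,h)=0$ we have $DN=0$, $D_b\Xi=0$ and
\[
D_h\Xi=\cL:=L-d_i^{-1}\la L\psi,\cdot\ra L\psi+\sum_{j\le 6}\la\cA_0e_j,\cdot\ra\cA_0e_j .
\]
With $h^\sharp=h-d_i^{-1}\la L\psi,h\ra\psi$, we find $\la\cL h,h\ra=\la Lh^\sharp,h^\sharp\ra+\sum_j\la\cA_0e_j,h\ra^2$. The first term controls the distance in $\cH_0$ from $h$ to $\mathrm{span}\{e_j\}$. Since $\mathbb A$ is invertible, it follows that $\la\cL h,h\ra\ge c|h|^2_\sigma$. Thus \eqref{coer} holds.

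\emph{Step 2: the reduced equation.} The implicit function theorem gives a unique small solution $h_0(b)\in\cH_{10}$ of $\Xi(b,h_0(b))=0$, smooth in $b$ and in the parameter. It satisfies $h_0(0)=0$, and $h_0'(b)=O(\delta)$ for $|b|\le C\delta$. Put $n(b)=N(b,h_0(b))$, so that $n(0)=0$.

Let $b_r=\la\cA e_6,f_r-f_l\ra$. For $h_r=f_r-f_l-b_r\chi$ we have $\mathsf y=0$, and also $\cQ(f_r)=0$. Hence $h_r=h_0(b_r)$ and $n(b_r)=0$. It follows that $U_i-U_{i-1}=b_r(r_i+O(\delta))$, and the Lax condition gives $\delta_i:=-b_r>0$. We claim that
\begin{equation}\label{nb}
n(b)=\nu(b)\,b\,(b+\delta_i),\qquad \nu(b)=\nu_0+O(\delta)\quad\text{for }|b|\le C\delta,
\end{equation}
where $\nu$ has bounded derivatives. It is enough to show that $n(b)=\nu_0b^2+O(b^3)$ at the base value.

There, $f=b\hat r+h_0(b)$ satisfies $P\cA_0f=0$ and $\cQ(f)=n(b)L\psi$. Write $f=m(V)+G$. Then $V=V_-+br_i+O(b^2)$ and $G=O(b^2)$, and consequently $G=-n(b)\psi+O(b^3)$. The relation $P\cA_0f=0$ is equivalent to
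\[
\Phi(V)-\Phi(V_-)-\lambda_i(V_-)(V-V_-)+BG=0 .
\]
Multiplying by $l_i$ and using \eqref{dual}, we get $\kappa_ib^2/2-d_in(b)=O(b^3)$. This proves \eqref{nb}.

\emph{Step 3: a fixed point.} Let $\hat x=\delta_ix$. We seek $b=-\delta_iW(\hat x)$ with $W=Y+\beta$, and $h=h_0(b)+\delta_i^2h_1(\hat x)$. Then \eqref{bh} becomes
\begin{equation}\label{fix}
\begin{aligned}
\beta'-\nu_0(1-2Y)\beta&=-\nu_0\beta^2+(\nu(b)-\nu_0)W(1-W)-\delta_i^{-2}\big(N(b,h)-n(b)\big),\\
\delta_i\cA h_1'+\cL h_1&=W'\cA h_0'(b)+\big(\cL h_1-\delta_i^{-2}\Xi(b,h)\big).
\end{aligned}
\end{equation}
With $\varsigma=(1+\hat x^2)^{1/2}$ and $k_j=8-2j$, we use the norms
\[
\sum_{\ell\le4}\|\varsigma^3\partial^\ell\beta\|\qquad\text{and}\qquad\sum_{\ell\le3}\sum_{j=0}^3\|\varsigma^j\partial^\ell h_1\|_{\sigma,k_j}.
\]
The right sides of \eqref{fix} are measured in the same way, with $\ell\le3$ and with $*$ in place of $\sigma$.

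Both operators on the left of \eqref{fix} have right inverses that are bounded uniformly in $\delta_i$. For the first, take $g\mapsto Y'(\hat x)\int_0^{\hat x}g/Y'$. Its kernel is bounded by $Ce^{-\nu_0|\hat x-\hat x'|}$. For the second, pair the equation $\delta_i\cA h_1'+\cL h_1=g$ with $\varsigma^{2j}(C+w^{2k_j})h_1$ and use \eqref{coer}. The transport term vanishes for $j=0$. For $j\ge1$, by \eqref{c1}, it is at most
\[
C\int\varsigma^{2j-1}|w^{k_j-1/2}h_1|\,|w^{k_j+3/2}h_1|\,d\hat x\le C\|\varsigma^jh_1\|_{\sigma,k_j}\|\varsigma^{j-1}h_1\|_{\sigma,k_{j-1}} .
\]
Induction on $j$ gives the bound, and derivatives commute with the equation. To obtain a solution, replace $\cA$ by $\cA\mathbf 1_{|\xi|\le R}$ and use the Fourier transform in $\hat x$ and the Lax-Milgram theorem. The bound is uniform in $R$, so a weak limit of the solution operators is the required inverse.

In the range considered, $D_hN$, $D_h\Xi-\cL$, $h_0'$ and $\nu-\nu_0$ are $O(\delta)$, and so are their derivatives in $\hat x$. By \eqref{c3} and the Sobolev inequality, the right side of \eqref{fix} has norm $O(\delta)$ at $(\beta,h_1)=0$, and Lipschitz constant $O(\delta+\rho)$ on the ball of radius $\rho\le1$. Hence \eqref{fix} has a solution of norm $O(\delta)$.

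\emph{Step 4: the bounds.} By the Sobolev inequality we have, in $\cH_2$,
\[
f_x=-\delta_i^2\big(Y'(\hat x)\hat r+O(\delta\varsigma^{-3})\big),\qquad f_{xx}=O(\delta_i^3\varsigma^{-3}).
\]
Both $V$ and $G$ are smooth functions of $f$. The microscopic part of $f_l+b\chi+h_0(b)$ vanishes at $b=0$ and $b=-\delta_i$, so it is a smooth multiple of $\delta_i^2W(1-W)$. Therefore $|\partial_x^\ell G|_{\sigma,2}\le C\delta_i^{2+\ell}\varsigma^{-3}$ for $\ell\le2$. Finally we pass to the variable $y$ with $dy=dx/v$. Since $y=(1+O(\delta))x$, we have $Y'(\delta_ix)-Y'(\delta_iy)=O(\delta\varsigma^{-3})$, and \eqref{sh} follows.
\end{proof}

\subsection{Rarefaction wave and viscous contact wave}
If the $i$-th wave is a rarefaction wave, we smooth it as in \cite{MN}. Put $\delta_i=(\lambda_i(U_i)-\lambda_i(U_{i-1}))/\kappa_i$. Define $V^i(t,y)$ on the rarefaction curve by
\[
\lambda_i(V^i)=\lambda_i(U_{i-1})+\kappa_i\delta_iY_i,\qquad \partial_tY_i+\lambda_i(V^i)\partial_yY_i=0,\qquad Y_i(0,y)=\tfrac12(1+\tanh y).
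\]
Set $\varpi_i=\delta_i\partial_yY_i$ and $G^i=-L_{V^i}^{-1}K(V^i)V^i_y$. Then $V^i$ solves the Euler system, and $V^i_y=\varpi_i(r_i+O(\delta))$. Let
\[
\zeta(t)=\frac{\delta}{1+\delta t},\qquad \bar\zeta(t)=\zeta(t)+\delta(1+t)^{-3/4}.
\]
The method of characteristics gives
\begin{equation}\label{rar}
|\partial_y^\ell V^i|\le C\varpi_i,\qquad \|\varpi_i\|_{L^\infty}+\|\partial^\ell_yV^i\|_{L^1\cap L^\infty}\le C\zeta\qquad(\ell=2,3).
\end{equation}
Hence $BG^i_y=\cR_0(V^i,G^i)$, $\cR_1(V^i,G^i)$ and their $y$-derivatives are $O(\zeta)$ in $L^1\cap L^\infty$, when $\cR_1$ is measured in $|\cdot|_*$.

The contact wave is constructed as in \cite{HXY}. Let $p_*$ and $u_*$ be the common pressure and velocity of $U_1$ and $U_2$, and put $\Psi(\theta)=(\theta/p_*,u_*,\frac32\theta+\frac12|u_*|^2)$. The vectors $\Psi'$ and $\Phi(\Psi)$ are constant. The subspace $\{z_{u_2}=z_{u_3}=0\}$ is the direct sum of $\R\Psi'$ and the range of $A(\Psi)$. It contains $BL_\Psi^{-1}K(\Psi)\Psi'$, by parity in $\xi_2$ and $\xi_3$. So there are smooth functions $\gamma(\theta)\in\R$ and $\Psi_1(\theta)\in\R^5$ with
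\begin{equation}\label{gam}
\gamma\Psi'+A(\Psi)\Psi_1=BL_\Psi^{-1}K(\Psi)\Psi' .
\end{equation}
Multiplying by $\eta''(\Psi)\Psi'$ and using \eqref{eta} and \eqref{dual}, we get $\gamma\,\Psi'\cdot\eta''\Psi'=d(\Psi')+O(\delta)$. Thus $\gamma\ge c$.

Let $\Theta=\Theta(y/\sqrt{1+t})$ be the self-similar solution of $\Theta_t=(\gamma(\Theta)\Theta_y)_y$ which joins the temperatures of $U_1$ and $U_2$. By \cite{AP,HXY}, there is $c_0>0$ such that
\begin{equation}\label{con}
|\partial_y^\ell\Theta|\le C\delta(1+t)^{1-\ell/2}\omega^2\quad(1\le\ell\le4),\qquad \omega:=(1+t)^{-1/2}e^{-c_0y^2/(1+t)} .
\end{equation}
With $\Psi=\Psi(\Theta)$ we set
\[
V^2=\Psi+\Psi_1(\Theta)\Theta_y,\qquad G^2=-L_\Psi^{-1}K(\Psi)\Psi'\Theta_y,\qquad \varpi_2=\delta(1+t)^{1/2}\omega^2\le\delta\omega .
\]
By \eqref{gam}, we have $\cR_0(V^2,G^2)=R_y$ with $R=\Psi_1(\Theta)\Theta_t+\Phi(V^2|\Psi)$. By \eqref{con}, the quantities $R$, $R_y$, $R_{yy}$, $BG^2_y$, $\cR_1(V^2,G^2)$ and $\partial_y\cR_1(V^2,G^2)$ are all $O(\delta\omega^2)$.

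\subsection{Construction of shifts and weight}
If the $i$-th wave is a shock, then from now on $V^i$, $G^i$, $\varpi_i$ and $Y_i:=Y(\delta_i\,\cdot)$ are evaluated at $y-c_it-X_i(t)$. For the other waves we put $X_i=0$. An absent $1$- or $3$-wave is treated as a rarefaction wave of strength zero. Define
\begin{equation}\label{ansatz}
\tV=V^1+V^2+V^3-U_1-U_2,\qquad \tG=G^1+G^2+G^3,\qquad \tf=m(\tV)+\tG,
\end{equation}
and
\[
\phi=V-\tV,\qquad H=G-\tG,\qquad g=f-\tf .
\]
For $i=1,3$ we write
\[
\varrho_i=\delta_i\partial_yY_i,\qquad z_i=l_i\cdot\phi,\qquad \phi^\perp_i=\phi-z_ir_i,\qquad \bar z_i=\int z_i\,\partial_yY_i\,dy .
\]
Note that $0\le\varrho_i\le C\varpi_i$. The shift of each shock is defined by
\begin{equation}\label{shift}
\dot X_i=\kappa_i\bar z_i,\qquad X_i(0)=0 .
\end{equation}
For bounded continuous $V$, the right side is continuous in $t$ and Lipschitz in $(X_1,X_3)$. So \eqref{shift} has a unique $C^1$ solution, and $|\dot X_i|\le C\|\phi\|_{L^\infty}$. The weight is
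\begin{equation}\label{weight}
a=\Theta\exp\big(\Lambda(\delta_3Y_3-\delta_1Y_1)\big),
\end{equation}
where the large constant $\Lambda$, which depends only on $Q$, is fixed in Lemma \ref{l0}. Weights which damp transversal waves go back to Goodman \cite{Go}. Put $\varpi=\varpi_1+\varpi_2+\varpi_3$. Then $a=1+O(\delta)$, $\|\varpi\|_{L^1\cap L^\infty}\le C\delta$, and
\begin{equation}\label{env}
|a_y|+\sum_{\ell=1}^2\big(|\partial_y^\ell\tV|+|\partial_y^\ell\tf|_{\sigma,2}\big)+\sum_{\ell=0}^2|\partial_y^\ell\tG|_{\sigma,2}\le C\varpi .
\end{equation}

\begin{lemma}\label{inter}
Let $\Omega_1,\Omega_2,\Omega_3$ be the three consecutive intervals into which the points $\pm t/2$ divide $\R$. If $\delta$ is small and $|\dot X_i|\le\frac14$, then
\begin{equation}\label{sep}
\|\varpi_i\|_{L^1\cap L^\infty(\R\setminus\Omega_i)}+\|\varpi_i(\tV-V^i)\|_{L^1\cap L^\infty}\le C\zeta .
\end{equation}
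Moreover,
\begin{equation}\label{res}
\cR_0(\tV,\tG)=-\sum_i\dot X_iV^i_y+S+R_y,\qquad \cR_1(\tV,\tG)=-\sum_i\dot X_iG^i_y+Z,
\end{equation}
where
\begin{equation}\label{resb}
\|S\|_{L^1}\le C\zeta,\qquad \|S\|_{H^1}+\|R\|_{H^2}+\|Z\|_*+\|Z_y\|_*\le C\bar\zeta .
\end{equation}
\end{lemma}

\begin{proof}
Recall that $\lambda_3(V_-)=\sqrt{5/3}$. The first norm in \eqref{sep} is at most $C\delta_i(1+\delta_it)^{-2}$ for a shock, and at most $C\delta e^{-ct}$ for the other waves. Both bounds are $O(\zeta)$. Integrating $V^k_y$, $k\ne i$, from the appropriate end of the line, we get $|\tV-V^i|\le C\zeta$ on $\Omega_i$. This proves \eqref{sep}. It also follows that $\|\varpi_i\varpi_k\|_{L^1\cap L^\infty}\le C\zeta$ for $i\ne k$.

The time derivatives enter \eqref{R} linearly. Every other term contains a factor $V_y$, $G$ or $G_y$. Thus $\cR_j(\tV,\tG)-\sum_i\cR_j(V^i,G^i)$ and its $y$-derivative are bounded pointwise by
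\[
C\sum_i\varpi_i|\tV-V^i|+C\sum_{i\ne k}\varpi_i\varpi_k .
\]
The residuals of the single waves were estimated above, and $\|\delta\omega^2\|\le C\delta(1+t)^{-3/4}$.
\end{proof}

\section{Local solution and a priori estimates}
We write $H^1$ for $H^1L^2_\xi$. The local theory is standard, and we state it in Eulerian coordinates.

\begin{theorem}\label{local}
There are $\ve_*,T_*>0$ with the following property. Let $f_0=m(V)+G$ satisfy
\begin{equation}\label{loc}
\|V-V_-\|_{L^\infty}+\|V_x\|+\|G\|_{H^1}\le\ve_* .
\end{equation}
Let $\underline f=m(\underline V)$, where $\underline V$ is a mollification of $V$ at unit scale. Then \eqref{kin} has a unique solution on $[0,T_*]$ with initial value $f_0$ and
\[
f-\underline f\in C([0,T_*];H^1)\cap L^2(0,T_*;H^1_x\cH_0).
\]
The norm of $f-\underline f$ in this space is $O(\ve_*)$. If $F_0\ge0$, then $F\ge0$.
\end{theorem}

\begin{proof}
We use the iteration $(\partial_t+\xi_1\partial_x)F^{n+1}=Q(F^n,F^{n+1})$, starting from $M_{\underline V}$. It preserves nonnegativity; see \cite{Guo,GS,AMUXY}. For $h^n=f^n-\underline f$ it reads
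\[
(\partial_t+\xi_1\partial_x)h^{n+1}-\Gamma(\sqrt\mu,h^{n+1})=\Gamma(\underline f+h^n,h^{n+1})+\Gamma(h^n,\sqrt\mu+\underline f)-\xi_1\underline f_x ,
\]
and $\|h^{n+1}(0)\|_{H^1}\le C\ve_*$. By \eqref{c2},
\[
-\la\Gamma(\sqrt\mu,h),h\ra=\la Lh+\Gamma(h,\sqrt\mu),h\ra\ge\tfrac12|h|_\sigma^2-C|h|^2 .
\]
Let $[\,\cdot\,]$ be the norm of the solution space. The $H^1_x$ energy estimate and the first bound in \eqref{c2} give, for $T_*\le1$,
\begin{align*}
[h^{n+1}]&\le C\ve_*+C\sqrt{T_*}\,[h^n]+C(\ve_*+[h^n])[h^{n+1}],\\
[h^{n+1}-h^n]&\le C(\sqrt{T_*}+[h^n])[h^n-h^{n-1}]+C(\ve_*+[h^n])[h^{n+1}-h^n].
\end{align*}
So the iteration converges if $\ve_*$ and $T_*$ are small. The second estimate, applied on short intervals, also gives uniqueness.
\end{proof}

We return to the mass coordinate and introduce
\[
\cD=\|\phi_y\|^2+\|H\|_\sigma^2+\|H_y\|_\sigma^2+\int(\varpi_1+\varpi_3)|\phi|^2dy,\qquad \cW=\int\omega^2|\phi|^2dy .
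\]

\begin{prop}\label{p1}
There are $\ve_1,\delta_0,C>0$ with the following property. Let $\delta\le\delta_0$, and let $f$ be a solution on $[0,t_1]$ in the class of Theorem \ref{local} such that
\begin{equation}\label{apri}
\sup_{[0,t_1]}\|(\phi,H)\|_{H^1}\le\ve\le\ve_1 .
\end{equation}
Then $\|g\|_{H^1}$ is equivalent to $\|(\phi,H)\|_{H^1}$, and
\begin{equation}\label{est}
\sup_{[0,t_1]}\|(\phi,H)\|^2_{H^1}+\int_0^{t_1}(\cD+\cW)\,dt\le C\big(\|(\phi,H)(0)\|^2_{H^1}+\delta^{1/3}\big).
\end{equation}
For a single shock the term $\delta^{1/3}$ may be omitted. In addition,
\begin{equation}\label{add}
\begin{gathered}
\|g_y\|_\sigma^2+\sum_i\delta_i|\dot X_i|^2\le C(\cD+\cW),\\
\|\partial_y(g_t+T(V)g_y+Lg)\|_*^2\le C(\cD+\cW+\bar\zeta^2).
\end{gathered}
\end{equation}
\end{prop}

The proof is given in Section 4.

\medskip
\noindent\textbf{Proof of Theorem \ref{th1.1}.} The bounds of Section 2 give $\sum_\pm\|\tV(0)-V_\pm\|_{L^2(\R_\pm)}\le C\delta^{1/2}$. Together with \eqref{small} and \eqref{env}, this yields
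\[
\|(\phi,H)(0)\|_{H^1}\le C(\ve_0+\delta^{1/2}).
\]
Fix $\ve\le\ve_1$ and $\delta_0$ so small that \eqref{apri} and \eqref{env} imply \eqref{loc} for $f(t)$. Then decrease $\ve_0$ and $\delta_0$ until the right side of \eqref{est} is less than $\ve^2/4$. Theorem \ref{local} and the continuity argument show that the solution is global and nonnegative, and that \eqref{est} holds with $t_1=\infty$. With \eqref{add}, this proves \eqref{main}.

To prove \eqref{limit}, regard $h=\partial_xg=v^{-1}g_y$ as a function of $(t,x,\xi)$. By \eqref{add},
\[
(\partial_t+\xi_1\partial_x+L+P)h=\mathsf s,\qquad \int_0^\infty\|\mathsf s\|_*^2\,dt<\infty .
\]
Given $t_0$, let $h^0$ solve the homogeneous equation with $h^0(t_0)=h(t_0)$. The energy estimate gives $\|(h-h^0)(t)\|^2\le\int_{t_0}^\infty\|\mathsf s\|_*^2dt$ for $t\ge t_0$.

We claim that $\|h^0(t)\|\to0$. The homogeneous flow is a contraction in $L^2$, so we may assume by density that $wh^0(t_0)\in L^2$. Then \eqref{coer} with $k=1$ shows that $\|h^0\|^2\le C\|h^0\|^2_{\sigma,1}$ is integrable in time. As $\|h^0\|$ is nonincreasing, the claim follows. Letting $t\to\infty$ and then $t_0\to\infty$, we get $\|g_y(t)\|\to0$. Now \eqref{limit} follows from $\sup_y|g|^2\le2\|g\|\|g_y\|$ and $|\dot X_i|\le C\|\phi\|_{L^\infty}$.

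Finally, consider a single shock. If $\delta_0\ll\ve_0$, a smooth local Maxwellian joining $M_{V_-}$ to $M_{V_+}$ satisfies \eqref{small}. By \eqref{limit}, the profile is a limit of nonnegative functions, so it is nonnegative. This last argument is that of \cite{LY}. \qed

\section{Proof of Proposition \ref{p1}}
Throughout this section \eqref{apri} is assumed, so Lemma \ref{inter} applies. The energy identities below involve at most one derivative of the solution, and they are justified by the usual regularization. Put
\[
\bar\ve=\ve+\delta^{1/2},\qquad \mathfrak e(t)=\zeta^{4/3}+\delta(1+t)^{-3/2},\qquad\text{so that}\quad\int_0^\infty\mathfrak e\,dt\le C\delta^{1/3}.
\]
We denote by $\Err$ any quantity bounded in absolute value by $C\bar\ve(\cD+\cW)+C\mathfrak e$.

From \eqref{shift}, $\varpi\le C\delta$ and $\varpi_2\le\delta\omega$, we obtain
\begin{equation}\label{e1}
\delta_i|\dot X_i|^2+|\dot X_i|\int\varpi_i|\phi|\le C\cD,\qquad \|\varpi\phi\|^2+\|\dot X_i\varpi_i\|^2\le C\delta(\cD+\cW).
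\end{equation}
We also have
\begin{equation}\label{e2}
\zeta\|\phi\|_{L^\infty}+\bar\zeta(\cD+\cW)^{1/2}+\int|B\tG_y||\phi|^2=\Err .
\end{equation}
Indeed, the first term is at most $C\zeta^{4/3}+C\|\phi\|^2\|\phi_y\|^2$. The second is at most $\delta^{1/2}(\cD+\cW)+\delta^{-1/2}\bar\zeta^2$, and $\delta^{-1/2}\bar\zeta^2\le C\mathfrak e$. For the third, $BG^i_y$ is $O(\delta\varpi_i)$ for a shock, $O(\zeta)$ in $L^1$ for a rarefaction wave, and $O(\delta\omega^2)$ for the contact wave.

Since $g=m(V)-m(\tV)+H$, we have in every Schwartz seminorm
\begin{equation}\label{e3}
g-H=m'_-\phi+O(\bar\ve|\phi|),\qquad g_y-H_y=m'_-\phi_y+O(\bar\ve|\phi_y|+\varpi|\phi|).
\end{equation}
Together with \eqref{e1}, this gives the equivalence of norms in Proposition \ref{p1} and the first line of \eqref{add}. The second line is contained in the next lemma.

\begin{lemma}\label{pert}
The perturbation satisfies
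\begin{align}
\phi_t+A_-\phi_y+BH_y&=N_0,\label{p0}\\
H_t+T(V)H_y-m'_-BH_y+K_-\phi_y+LH&=N_1,\label{pH}\\
g_t+T(V)g_y+Lg&=N_2,\label{pg}
\end{align}
where
\begin{equation}\label{Nb}
\|N_0\|+\|N_1\|_*+\|\partial_yN_2\|_*\le C\bar\ve(\cD+\cW)^{1/2}+C\bar\zeta .
\end{equation}
\end{lemma}

\begin{proof}
For a function $\Upsilon$ of $V$, write $\Delta\Upsilon=\Upsilon(V)-\Upsilon(\tV)$. Subtracting \eqref{res} from $\cR_0=\cR_1=0$, we find
\begin{align*}
N_0={}&-(A(V)-A_-)\phi_y-\Delta A\,\tV_y+\sum\dot X_iV^i_y-S-R_y,\\
N_1={}&(m'(V)-m'_-)BH_y-(K(V)-K_-)\phi_y-(L_V-L)H+\Gamma(G,H)+\Gamma(H,\tG)\\
&-\Delta T\,\tG_y+\Delta m'\,B\tG_y-\Delta K\,\tV_y-(L_V-L_{\tV})\tG+\sum\dot X_iG^i_y-Z .
\end{align*}
We have $|V-V_-|+|G|+|f|\le C\bar\ve$. Hence \eqref{c2} and \eqref{env} give
\[
|N_0|+|N_1|_*\le C\bar\ve(|\phi_y|+|H|_\sigma+|H_y|_\sigma)+C\varpi|\phi|+C\sum|\dot X_i|\varpi_i+|S|+|R_y|+|Z|_* .
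\]
By \eqref{e1} and \eqref{resb}, this proves \eqref{Nb} for $N_0$ and $N_1$.

Next, \eqref{ident} gives
\[
N_2=\Gamma(f,g)+\Gamma(g,\tf)-\Delta T\,\tf_y-m'(\tV)\cR_0(\tV,\tG)-\cR_1(\tV,\tG).
\]
The $y$-derivatives of the last three terms are bounded as required by \eqref{env}, \eqref{resb} and \eqref{e1}. The $y$-derivative of the first two is
\[
\Gamma(\tf_y,g)+\Gamma(g,\tf_y)+\Gamma(f,g_y)+\Gamma(g_y,\tf+g-H)+\Gamma(g_y,H).
\]
By \eqref{c2} and \eqref{e3}, its norm $|\cdot|_*$ is at most $C\varpi|g|_\sigma+C\bar\ve|g_y|_\sigma+C|g_y||H|_\sigma$. The first two terms are controlled by \eqref{e1} and \eqref{e3}. The last one has $L^2_y$ norm at most $C\|g_y\|\sup_y|H|_\sigma\le C\ve\cD^{1/2}$.
\end{proof}

By \eqref{e2}, the product of the right side of \eqref{Nb} with $(\cD+\cW)^{1/2}$ is $\Err$.

We need two more inequalities. The first is the Poincar\'e inequality of \cite{KV}:
\begin{equation}\label{poin}
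\int_0^1\Big|h-\int_0^1h\Big|^2dY\le\frac12\int_0^1Y(1-Y)|h'|^2dY .
\end{equation}
The second controls the tails of a shock profile:
\begin{equation}\label{hardy}
\int\varpi_i|\phi|^2\le C\int\varrho_i|\phi|^2+C\|\phi_y\|^2\qquad(i=1,3).
\end{equation}
For a rarefaction wave $\varpi_i=\varrho_i$. For a shock, integrate $|\phi(y)|^2\le2|\phi(y')|^2+2|y-y'|\|\phi_y\|^2$ against $\varpi_i(y)\,\partial_yY_i(y')\,dy\,dy'$. This measure has mass $O(\delta_i)$, and the integral of $|y-y'|$ against it is $O(1)$.

\subsection{Estimates for weighted relative entropy}
Define
\[
\sE_0=\int\Big(a\,\eta(V|\tV)+\frac v2|H|^2\Big)dy,\qquad D=\int d(\phi_y)\,dy .
\]
The weight $a$ does not multiply $H$. The term $D$ does not occur in the balance law for $\sE_0$. As in \cite{GH}, we add and subtract a fraction of it.

\begin{lemma}\label{l0}
If $\Lambda$ is fixed large enough, then
\begin{equation}\label{I}
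\ddt\sE_0+\|H\|_\sigma^2+c\int(\varrho_1+\varrho_3)|\phi|^2\le\frac34D+\Err .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eta}, the relative entropy flux is
\[
q=-\eta'(\tV)\cdot(\Phi(V)-\Phi(\tV))=-\eta'(\tV)\cdot\Phi(V|\tV)=\tfrac12\phi\cdot\eta''_-A_-\phi+O(\bar\ve|\phi|^2).
\]
The relative entropy identity and \eqref{res} give
\[
\ddt\int a\,\eta(V|\tV)=I_1+I_2+I_3+I_4,
\]
where
\begin{align*}
I_1&=\int\big(a_t\,\eta(V|\tV)+a_yq-a\,\tV_y\cdot\eta''(\tV)\Phi(V|\tV)\big),\\
I_2&=\sum_i\dot X_i\int a\,V^i_y\cdot\eta''(\tV)\phi,\\
I_3&=-\int a\,(\eta'(V)-\eta'(\tV))\cdot BH_y,\\
I_4&=-\int a\big(\eta'(V|\tV)\cdot B\tG_y+\eta''(\tV)\phi\cdot(S+R_y)\big).
\end{align*}

\emph{Step 1: the microscopic terms.} Integrate the term $R_y$ by parts. Then \eqref{resb}, \eqref{e1} and \eqref{e2} show that $I_4=\Err$. Next,
\[
\partial_y\big[a(\eta'(V)-\eta'(\tV))\big]=\eta''_-\phi_y+O(\bar\ve|\phi_y|+\varpi|\phi|),\qquad |BH|\le C|H|_\sigma .
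\]
By \eqref{dual}, it follows that $I_3=(K_-\phi_y,H)+\Err$.

Since $v_t=\partial_yu_1$, every function $h(t,y,\xi)$ satisfies
\begin{equation}\label{skew}
v\,h\,(h_t+T(V)h_y)=\tfrac12(vh^2)_t+\tfrac12\big((\xi_1-u_1)h^2\big)_y .
\end{equation}
Pair \eqref{pH} with $vH$. The term $m'_-BH_y$ lies in $\cN$ and drops out. As $v=1+O(\bar\ve)$, we get
\[
\ddt\int\frac v2|H|^2+\|H\|_\sigma^2=-(K_-\phi_y,H)+\Err .
\]
Therefore
\begin{equation}\label{s1}
\ddt\sE_0+\|H\|_\sigma^2=I_1+I_2+\Err .
\end{equation}
We split $I_1$ according to the three summands of $\log a$ and of $\tV_y$.

\emph{Step 2: the contact wave.} Its contribution to $I_1$ is
\[
\int a\Big(\frac{\Theta_t}\Theta\eta(V|\tV)+\frac{\Theta_y}\Theta q-V^2_y\cdot\eta''(\tV)\Phi(V|\tV)\Big).
\]
Here $\Theta_t=O(\delta\omega^2)$ and $V^2_y=\Psi'\Theta_y+O(\delta\omega^2)$. Differentiating $\eta'(\Psi(\theta))=\theta^{-1}(-p_*,u_*,-1)$ gives $\eta''(\Psi)\Psi'=-\eta'(\Psi)/\Theta$. Hence
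\[
\Psi'\cdot\eta''(\tV)\Phi(V|\tV)=q/\Theta+O(|\tV-\Psi||\phi|^2),
\]
and the terms of order $\Theta_y$ cancel. What remains is at most $C\delta\cW+C\int\varpi_2|\tV-V^2||\phi|^2$. This is $\Err$, by \eqref{sep} and \eqref{e2}.

\emph{Step 3: the weight across the acoustic waves.} Let $i\in\{1,3\}$. We have $\partial_tY_i=-(\lambda_i(V_-)+O(\bar\ve))\partial_yY_i$. So the $i$-th factor of $a$ contributes
\begin{equation}\label{s3}
(i-2)\frac\Lambda2\int\varrho_i\,\phi\cdot\eta''_-(A_--\lambda_i(V_-))\phi+\Err\le-c\Lambda\int\varrho_i|\phi_i^\perp|^2+\Err .
\end{equation}
We have used that $\lambda_1$ is the smallest eigenvalue and $\lambda_3$ the largest. In the rest of this proof, only the constants inside $\Err$ depend on $\Lambda$.

Next, $V^i_y=\pm\varrho_ir_i+O(\delta\varpi_i)$, with the upper sign for a rarefaction wave and the lower sign for a shock. Thus
\begin{equation}\label{s4}
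-\int a\,V^i_y\cdot\eta''(\tV)\Phi(V|\tV)\le\mp\frac{\kappa_i}2\int\varrho_iz_i^2+C\int\varrho_i|\phi||\phi_i^\perp|+\Err .
\end{equation}
For a rarefaction wave and large $\Lambda$, the sum of \eqref{s3} and \eqref{s4} is at most $-c\int\varrho_i|\phi|^2+\Err$.

\emph{Step 4: the shocks.} By \eqref{sh}, \eqref{shift} and \eqref{e1}, the $i$-th term of $I_2$ is
\begin{equation}\label{s5}
-\delta_i\dot X_i\bar z_i+\Err=-\kappa_i\delta_i\bar z_i^2+\Err .
\end{equation}
Two shocks must share the term $D$. For this purpose put $\phi^1(y)=\phi(\min\{y,0\})$ and $\phi^3(y)=\phi(\max\{y,0\})$. Then $D=D_1+D_3$, where $D_i=\int d(\phi^i_y)dy$.

Take $Y=Y_i$ as the variable, so that $dY/dy=\frac{\kappa_i\delta_i}{2d_i}Y(1-Y)$ by \eqref{logistic}. The form $d$ is a sum of squares of linear forms. Applying \eqref{poin} to each of them gives
\[
D_i=\frac{\kappa_i\delta_i}{2d_i}\int_0^1Y(1-Y)\,d(\phi^i_Y)\,dY\ge\frac{\kappa_i\delta_i}{d_i}\int_0^1d\Big(\phi^i-\int_0^1\phi^i\Big)dY .
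\]
By \eqref{sep}, replacing $\phi^i$ by $\phi$ on the right costs at most $C\zeta\|\phi\|^2_{L^\infty}=\Err$. Also, $d(zr_i+z')\ge\frac56d_iz^2-C|z'|^2$ for $z\in\R$ and $z'\in\R^5$. Hence
\begin{equation}\label{s6}
-\frac34D_i\le-\frac58\kappa_i\Big(\int\varrho_iz_i^2-\delta_i\bar z_i^2\Big)+C\int\varrho_i|\phi_i^\perp|^2+\Err .
\end{equation}
Add \eqref{s3}--\eqref{s6}. The contribution of the shock to $I_1+I_2$, minus $\frac34D_i$, is at most
\[
-\frac{\kappa_i}8\int\varrho_iz_i^2-\frac38\kappa_i\delta_i\bar z_i^2+C\int\varrho_i|\phi||\phi_i^\perp|-(c\Lambda-C)\int\varrho_i|\phi_i^\perp|^2+\Err .
\]
For large $\Lambda$ this is at most $-c\int\varrho_i|\phi|^2+\Err$. Inserting these bounds in \eqref{s1} proves \eqref{I}.
\end{proof}

\subsection{High-order energy estimates}
One derivative is enough. What matters is that the right side of the next estimate contains only error terms.

\begin{lemma}\label{l1}
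Let $\sE_1=\frac12\int v^{-1}|g_y|^2dy$. Then
\begin{equation}\label{II}
\ddt\sE_1+c\|H_y\|_\sigma^2\le\Err .
\end{equation}
\end{lemma}

\begin{proof}
The operators $v^{-1}\partial_y$ and $\partial_t+T(V)\partial_y$ commute, since in Eulerian coordinates they are $\partial_x$ and $\partial_t+\xi_1\partial_x$. Apply $v^{-1}\partial_y$ to \eqref{pg}, pair with $g_y$, and use \eqref{skew} with $h=v^{-1}g_y$. This gives
\[
\ddt\sE_1+\int v^{-1}|(I-P)g_y|_\sigma^2\,dy\le C\|\partial_yN_2\|_*\|g_y\|_\sigma=\Err .
\]
By \eqref{e3} and \eqref{e1}, $\|(I-P)g_y-H_y\|_\sigma^2=\Err$, and the lemma follows.
\end{proof}

\subsection{Dissipative estimates}
We now recover $D$ by cross terms of the type introduced in \cite{SK}. The coefficient of $\|H\|_\sigma^2$ in \eqref{III} must be less than $4/3$ for this to be compatible with \eqref{I}.

\begin{lemma}\label{l2}
We have
\begin{align}
2\ddt(H,J\phi_y)+D&\le\|H\|_\sigma^2+C\|H_y\|_\sigma\cD^{1/2}+\Err,\label{III}\\
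-\ddt(\phi_{u_1},\partial_y\phi_v)+\frac12\|\partial_y\phi_v\|^2&\le CD+C\|H_y\|_\sigma^2+\Err .\label{IV}
\end{align}
\end{lemma}

\begin{proof}
Pair \eqref{pH} with $J\phi_y\in\cN^\perp$. Since $(H_t,J\phi_y)=\ddt(H,J\phi_y)+(H_y,J\phi_t)$, we get
\[
\ddt(H,J\phi_y)+D=-(LH,J\phi_y)-(H_y,J\phi_t+T(V)J\phi_y)+\Err .
\]
By the Cauchy-Schwarz inequality for $L$ and \eqref{dform}, the first term on the right is at most $\frac12\|H\|_\sigma^2+\frac12D$. The range of $J$ lies in $\cH_2$, so the second term is at most $C\|H_y\|_\sigma(\|\phi_t\|+\|\phi_y\|)$. By \eqref{p0}, $\|\phi_t\|\le C\cD^{1/2}+\|N_0\|$. This proves \eqref{III}.

The first two components of \eqref{p0} are
\[
\partial_t\phi_v-\partial_y\phi_{u_1}=(N_0)_v,\qquad \partial_t\phi_{u_1}-\partial_y\phi_v+\tfrac23\partial_y\phi_E+(BH_y)_{u_1}=(N_0)_{u_1}.
\]
They give
\[
\ddt(\phi_{u_1},\partial_y\phi_v)=\|\partial_y\phi_v\|^2-\|\partial_y\phi_{u_1}\|^2-\big(\tfrac23\partial_y\phi_E+(BH_y)_{u_1},\partial_y\phi_v\big)+\Err .
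\]
Now \eqref{IV} follows from \eqref{dform} and Young's inequality.
\end{proof}

It remains to bound $\cW$. We use the heat kernel multipliers of Huang, Li and Matsumura \cite{HLM}.

\begin{lemma}\label{l3}
For $t\le t_1$,
\begin{equation}\label{V}
\int_0^t\cW\le C\sup_{[0,t]}\|\phi\|^2+C\int_0^t(\cD+\mathfrak e).
\end{equation}
\end{lemma}

\begin{proof}
Put $\Sigma=\cD^{1/2}(\cD+\cW)^{1/2}$. We estimate five scalar functions $z$. Each of them satisfies $|z|\le C|\phi|$ and $|z_y|\le C(|\phi_y|+\varpi|\phi|)$.

\emph{The degenerate fields.} Let $I$ be one of the functions $\eta,u_2,u_3$ of $V$, and let $z=I(V)-I(\tV)$. Since $I'A=0$,
\[
z_t=-I'(V)BH_y-(I'(V)-I'(\tV))B\tG_y+I'(\tV)\Big(\sum\dot X_iV^i_y-S-R_y\Big).
\]
The function $k=\int_{-\infty}^y\omega$ is bounded and satisfies $4c_0k_t=\omega_y$. Hence
\[
\ddt\int k^2z^2=2\int k^2zz_t-\frac1{2c_0}\int(\omega^2z^2+2k\omega zz_y).
\]
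In $\int k^2zz_t$ we integrate the terms $BH_y$ and $R_y$ by parts. The result is bounded by
\begin{equation}\label{parts}
C\int(|H|_\sigma+|R|)\big(|\phi_y|+(\varpi+\omega)|\phi|\big)\le C\Sigma+\Err .
\end{equation}
The other terms of $\int k^2zz_t$ are at most $C\cD+\Err$, by \eqref{e1} and \eqref{e2}. Therefore
\begin{equation}\label{w1}
\ddt\int k^2z^2+\frac1{2c_0}\int\omega^2z^2\le C\Sigma+\Err .
\end{equation}

\emph{The acoustic fields.} For $j=1,3$, let $l_j(V)$ be a smooth left eigenvector of $A(V)$ equal to $l_j$ at $V_-$, and let $z=l_j(V)\cdot\phi$. We have $|V_t|+|V_y|\le C(\varpi+|\phi_y|+|H_y|_\sigma)$. So \eqref{p0} and the formula for $N_0$ give
\[
z_t+\lambda_j(V)z_y=l_j(V)\cdot\Big(-BH_y+\sum\dot X_iV^i_y-S-R_y\Big)+O\big(|\phi|(\varpi+|\phi_y|+|H_y|_\sigma)\big).
\]
Multiply by $2(2-j)\hat kz$, where $\hat k=\int_{-\infty}^y\omega^2$. Note that $\hat k\le C(1+t)^{-1/2}$ and $|\hat k_t|\le C(1+t)^{-3/2}$. The first term on the right is treated as in \eqref{parts}, \eqref{e1} and \eqref{e2}. We obtain
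\begin{align*}
(2-j)\ddt\int\hat kz^2+\int|\lambda_j(V)|\omega^2z^2\le{}&C\Sigma+\Err+C(1+t)^{-3/2}\|\phi\|^2\\
&+C\int\hat k|\phi|^2(\varpi+|\phi_y|+|H_y|_\sigma).
\end{align*}
Since $\hat k\varpi_2\le C\delta\omega^2$, we have $\int\hat k\varpi|\phi|^2\le C\cD+C\delta\cW$. The rest of the last integral is at most
\[
C(1+t)^{-1/2}\|\phi\|^{3/2}\cD^{3/4}\le\cD+C(1+t)^{-2}\|\phi\|^6 .
\]

At $V_-$ the linear parts of the five functions $z$ form a basis of left eigenvectors, so $|\phi|^2\le C\sum z^2$. We add the five inequalities and integrate in time. The terms $\cW$ in $\Sigma$ and $\Err$ are absorbed by Young's inequality and the smallness of $\bar\ve$. This gives \eqref{V}.
\end{proof}

We can now finish the proof of Proposition \ref{p1}. Add \eqref{I} and $\frac78$ times \eqref{III}. This leaves $\frac18(\|H\|_\sigma^2+D)$ on the left side. Next add $c_*$ times \eqref{IV}, with $c_*$ small. By \eqref{dform} and \eqref{hardy}, the left side now controls $c(\cD-\|H_y\|_\sigma^2)$, while the right side is at most $C\|H_y\|_\sigma\cD^{1/2}+\Err$. Finally add $C_*$ times \eqref{II}, with $C_*$ large. For
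\[
\sE=\sE_0+\tfrac74(H,J\phi_y)-c_*(\phi_{u_1},\partial_y\phi_v)+C_*\sE_1
\]
we obtain
\[
\ddt\sE+c\cD\le C\bar\ve(\cD+\cW)+C\mathfrak e .
\]
The constants $\Lambda$, $c_*$ and $C_*$ do not depend on $\bar\ve$. If $C_*$ is large and $\bar\ve$ is small, \eqref{e3} shows that $\sE$ is equivalent to $\|(\phi,H)\|_{H^1}^2$. Integrating in time, using \eqref{V} and taking $\bar\ve$ small, we obtain \eqref{est}.

For a single shock we have $S=R=Z=0$ and $\Theta$ is constant. In Step 4 of Lemma \ref{l0} we may then take $\phi^i=\phi$. Thus $\zeta$, $\bar\zeta$ and $\mathfrak e$ can be replaced by zero throughout. \qed

\section{Proof of Theorem \ref{th2}}
The function $f(t,x,\xi)=f^\tau(\tau t,\tau x,\xi)$ solves the problem with $\tau=1$, to which Theorem \ref{th1} applies. Since $V^E$ is self-similar, it suffices to prove that
\begin{equation}\label{goal}
\|f(t)-m(V^E(t))\|^2_{L^2_{x,\xi}}\le C(1+t)^{1/2}.
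\end{equation}

Let $\bar V(t,y)$ be the solution of \eqref{euler}. We first compare it with $\tV$ in $L^1_y$. A shock contributes at most $C+C\delta_i|X_i(t)|$, by \eqref{sh}, and $\delta_i|X_i(t)|\le Ct^{1/2}$, by \eqref{main}. A rarefaction wave contributes at most $C\delta$, by the $L^1$ contraction for the Burgers equation. The contact wave contributes at most $C\delta(1+t)^{1/2}$. Thus
\begin{equation}\label{l1b}
\|(\tV-\bar V)(t)\|_{L^1}\le C(1+t)^{1/2}.
\end{equation}
The norms $\|g\|$, $\|\tG\|$ and $\|\tV-\bar V\|_{L^\infty}$ are bounded. Hence
\begin{equation}\label{lag}
\|f(t)-m(\bar V(t))\|^2_{L^2_{y,\xi}}\le C(1+t)^{1/2}.
\end{equation}

It remains to compare the two mass coordinates. Let $x(t,y)$ and $\bar x(t,y)$ be the Eulerian positions associated with $V$ and $\bar V$, and put $\varkappa=x-\bar x$. Then $\varkappa_y=v-\bar v$, $\varkappa_t=u_1-\bar u_1$ and $\varkappa(0,0)=0$. Fix $(t,y)$ and let $\ell=1+t+|y|$. By \eqref{l1b} and the bound on $\|\phi\|$,
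\[
\int_{-\ell}^\ell|V-\bar V|(t',y')\,dy'\le C\ell^{1/2}\qquad(0\le t'\le t).
\]
So the oscillation of $\varkappa(t',\cdot)$ on $[-\ell,\ell]$ is at most $C\ell^{1/2}$, and its mean over this interval changes by at most $Ct\ell^{-1/2}$ during $[0,t]$. Therefore $|\varkappa(t,y)|\le C(1+t+|y|)^{1/2}$.

It follows that $V^E(t,x(t,y))=\bar V(t,\hat y)$ for some $\hat y=\hat y(t,y)$ with $|\hat y-y|\le C(1+t+|y|)^{1/2}$. The function $\bar V(t,\cdot)$ has total variation $O(\delta)$ and is constant on each of the half-lines $\pm y>2t$. Consequently
\[
\int|\bar V(t,\hat y)-\bar V(t,y)|^2dy\le C(1+t)^{1/2}.
\]
Together with \eqref{lag} and $dx=v\,dy$, this proves \eqref{goal}. \qed

\end{document}
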